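\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cal}{Cal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Hofer Energy is $C^0$ Lower Semicontinuous on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every compact symplectic surface the Hofer norm is lower semicontinuous for the uniform topology. This answers a question of Le Roux. It follows that the Hofer norm is invariant under conjugation by area-preserving homeomorphisms, and that its analogues for finite energy homeomorphisms and for hameomorphisms agree with it on smooth maps. The proof rests on Lagrangian mean curvature flow and uses no holomorphic curves.
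\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact connected surface, of any genus and possibly with boundary, and let $\omega$ be an area form on it. A Hamiltonian is a smooth function $H:[0,1]\times\Sigma\to\R$ which vanishes near the boundary. Its flow $\phi_H^t$ is generated by the vector field defined by $\omega(X_{H_t},\cdot)=-dH_t$, and the time-one maps form the group $\Ham_c(\Sigma)$. With $\osc=\max-\min$, the Hofer norm, or energy, of $\varphi\in\Ham_c(\Sigma)$ is
\[
\norm{\varphi}:=\inf_{\phi^1_H=\varphi}\norm{H}_{(1,\infty)},
\qquad\text{where}\quad
\norm{H}_{(1,\infty)}:=\int_0^1\osc H_t\,dt .
\]
The formula $d_H(\varphi,\psi):=\norm{\varphi\psi^{-1}}$ defines a bi-invariant metric \cite{Ho90,LM}, which satisfies $d_H(\phi^1_H,\phi^1_K)\leq\norm{H-K}_{(1,\infty)}$. We also fix a Riemannian distance $d$ on $\Sigma$ and set $d_{C^0}(\varphi,\psi):=\max_x d(\varphi(x),\psi(x))$. Area-preserving maps are always assumed to preserve the orientation.

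The definition of the energy involves the smooth structure. Many of the known lower bounds, on the other hand, only depend on how the map moves a few curves or discs. The aim of this paper is to show that information of this topological kind accounts for all of the energy.

\subsection{Topological lower bounds for the energy}

Le Roux \cite{LR} proposed to look for lower bounds on the energy which survive $C^0$-small perturbations, and to study the energy needed to move discs in a prescribed way. Following this idea, Morabito \cite{Mo} bounded the energy of a diffeomorphism of the disc preserving a Lagrangian link in terms of its braid type. Chen \cite{Ch} showed that the resulting pseudonorms on braid groups are non-degenerate, and Morabito and Trifa \cite{MT} extended both results to higher genus. Braids are also the source of the lower bounds in the recent solution of the equator problem by Polterovich and Shelukhin \cite{PS26}. In a parallel development, $C^0$-continuous lower bounds were obtained from quasimorphisms \cite{EPP}, from the spectral norm \cite{BHS}, and from the spectral invariants of periodic Floer homology and of links \cite{CHS1,CHS2,PS23,CHMSS}.

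Each of these results estimates the energy by a particular invariant. The underlying problem is whether the energy itself is stable, and it was raised in \cite{LR}:
\begin{quote}
\emph{If a Hamiltonian diffeomorphism is a uniform limit of Hamiltonian diffeomorphisms of energy at most $E$, is its energy at most $E$?}
\end{quote}
In $\R^{2n}$, for maps supported in a fixed compact set, this follows from Hofer's $C^0$-energy inequality \cite{Ho93}. That inequality relies on the infinite volume of the ambient space, and it fails on compact surfaces. There, the energy-capacity inequality \cite{LM} settles the case where the energies tend to zero. To our knowledge the question has remained open for every compact surface; see \cite{CHS2} and \cite[Section 1]{Bu}.

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $\Sigma$ be any compact connected symplectic surface. If a sequence $\varphi_n\in\Ham_c(\Sigma)$ converges uniformly to $\varphi\in\Ham_c(\Sigma)$, then
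\begin{equation}\label{eq:lsc}
\norm{\varphi}\leq\liminf_{n\to\infty}\norm{\varphi_n}.
\end{equation}
If $\Sigma$ is closed, then for every $\varphi$ there is a constant $C_\varphi$ such that
\begin{equation}\label{eq:linear}
\norm{\varphi}\leq\norm{\psi}+C_\varphi\, d_{C^0}(\varphi,\psi)
\qquad\text{for all }\psi\in\Ham_c(\Sigma).
\end{equation}
\end{thm}

\begin{rem}
The norm is not continuous, and $C_\varphi$ has to depend on $\varphi$. Indeed, every $C^0$-neighbourhood of the identity contains maps of arbitrarily large energy. This is seen from the Calabi homomorphism when there is boundary, and from the invariants of \cite{CHS2,PS23,CHMSS} otherwise. The linear rate in \eqref{eq:linear} is optimal in general: for a non-trivial flow the function $t\mapsto\norm{\phi^t_H}$ is Lipschitz and non-constant, so its derivative is non-zero somewhere.
\end{rem}

The first consequence is a converse to the estimates by moving discs. Let $\mathcal T$ be a finite cell decomposition of $\Sigma$. In analogy with the norms on braid groups of \cite{Mo,MT}, consider the energy needed to move the cells as $\varphi$ does:
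\[
\norm{\varphi}_{\mathcal T}:=\inf\{\norm{\psi} : \psi(T)=\varphi(T)\text{ for every closed $2$-cell $T$ of }\mathcal T\}.
\]

\begin{cor}
For every $\varphi\in\Ham_c(\Sigma)$, we have $\norm{\varphi}_{\mathcal T}\to\norm{\varphi}$ as the mesh of $\mathcal T$ tends to zero. If $\Sigma$ is closed, the error is $O(\mathrm{mesh}\,\mathcal T)$.
\end{cor}
\begin{proof}
Clearly $\norm{\varphi}_{\mathcal T}\leq\norm{\varphi}$. Every competitor $\psi$ satisfies $d_{C^0}(\varphi,\psi)\leq\mathrm{Lip}(\varphi)\cdot\mathrm{mesh}\,\mathcal T$, so Theorem \ref{thm:main} applies.
\end{proof}

Next, the energy is an invariant of topological conjugacy. For the Calabi homomorphism the corresponding statement is due to Gambaudo and Ghys \cite{GG}.

\begin{cor}\label{cor:conj}
Let $h$ be an area-preserving homeomorphism of $\Sigma$ which is the identity near the boundary. If $\varphi$ and $h\varphi h^{-1}$ both belong to $\Ham_c(\Sigma)$, then $\norm{h\varphi h^{-1}}=\norm{\varphi}$.
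\end{cor}
\begin{proof}
By \cite{Oh06,Si}, $h$ is a uniform limit of area-preserving diffeomorphisms $h_n$. The maps $h_n\varphi h_n^{-1}$ have energy $\norm{\varphi}$ and converge uniformly to $h\varphi h^{-1}$. Hence $\norm{h\varphi h^{-1}}\leq\norm{\varphi}$, and the situation is symmetric.
\end{proof}

Two notions of energy for homeomorphisms are in use. The first is
\[
\norm{h}_0:=\inf\Big\{\liminf_n\norm{\varphi_n} : \varphi_n\in\Ham_c(\Sigma),\ \varphi_n\to h\text{ uniformly}\Big\}\in[0,\infty],
\]
whose finiteness defines the finite energy homeomorphisms \cite{CHS1,CHS2}. The second comes from the work of Oh and M\"uller \cite{OM}. A homeomorphism $h$ is a hameomorphism if there is a sequence $H_n$, Cauchy for $\norm{\cdot}_{(1,\infty)}$, whose flows converge uniformly to an isotopy of homeomorphisms ending at $h$. Its norm $\norm{h}_{OM}$ is the infimum of $\lim_n\norm{H_n}_{(1,\infty)}$ over such sequences. (When there is boundary, the sequences are often required to have a common compact support in the interior. This does not affect the next statement or its proof.) M\"uller asked whether $\norm{\cdot}_{OM}$ restricts to the Hofer norm; see \cite{Ka}. On surfaces it does.

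\begin{thm}\label{thm:homeo}
On every compact connected symplectic surface:
\begin{itemize}
\item[i)] $\norm{\varphi}_0=\norm{\varphi}_{OM}=\norm{\varphi}$ for every $\varphi\in\Ham_c(\Sigma)$;
\item[ii)] $\norm{h}_0=\norm{h}_{OM}$ for every hameomorphism $h$;
\item[iii)] if a $d_H$-Cauchy sequence converges uniformly to $\varphi\in\Ham_c(\Sigma)$, then it converges to $\varphi$ for $d_H$.
\end{itemize}
\end{thm}

\subsection{Structure of the paper}

Suppose that $\psi$ is at uniform distance $r$ from $\varphi$, and take a nearly shortest Hamiltonian path from the identity to $\psi$. We deform the graphs of all the maps in this path by mean curvature flow, for a time of order $r^2$. A theorem of M.-T. Wang, specific to dimension two, guarantees that they remain graphs of area-preserving diffeomorphisms.

In Section \ref{sec:flow} we show, by the maximum principle, that the length of the path grows at most by a factor $1+O(r^2)$. In Section \ref{sec:smoothing} we show that its endpoint becomes $C^1$-close to $\varphi$, however large the derivatives of $\psi$ are. Section \ref{sec:proof} deduces Theorem \ref{thm:main}, first for closed surfaces and then, through a branched cover, for surfaces with boundary. Theorem \ref{thm:homeo} is proved in Section \ref{sec:homeo}. In Section \ref{sec:simple} we observe that the non-simplicity theorem of \cite{CHS1} follows in a few lines, which gives a proof of it without Floer theory.

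\section{Mean curvature flow and Hofer lengths}\label{sec:flow}

In this section and the next, $S$ is a closed connected oriented surface with a metric of constant curvature $\kappa$ and area form $\omega$. We equip $X:=S\times S$ with the product metric and the K\"ahler form $\Omega:=(-\omega)\oplus\omega$, and write $\Omega(U,V)=\langle JU,V\rangle$. The Ricci form of $X$ is $\kappa\Omega$. Graphs of area-preserving diffeomorphisms are Lagrangian in $X$.

We use the following result. It is stated in \cite[Theorem 1.1]{W05} for $\kappa\in\{-1,0,1\}$, and the general case follows by scaling.

\begin{thm}[M.-T. Wang \cite{W01,W05}]\label{thm:wang}
Let $\psi$ be an area-preserving diffeomorphism of $S$. The mean curvature flow in $X$ starting from the graph of $\psi$ exists smoothly for all times $\tau\geq0$. At each time it is the graph of an area-preserving diffeomorphism of $S$.
\end{thm}

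We denote this diffeomorphism by $\M_\tau\psi$. When the graphs are parametrised by the first factor, the flow is a strictly parabolic quasilinear system, written out in \eqref{eq:system} below. Its solutions are therefore unique, and they depend smoothly on parameters in the initial map. The diagonal is totally geodesic, so $\M_\tau\id=\id$.

To treat surfaces with boundary we need to keep track of a symmetry. Let $G$ be a finite group of orientation-preserving isometries of $S$. We write $\Ham^G(S)$ for the group of time-one maps of $G$-invariant Hamiltonians, and $\norm{\cdot}_G$ for the Hofer norm computed with invariant Hamiltonians only.

\begin{prp}\label{prp:length}
If $\psi\in\Ham^G(S)$ and $\tau\geq 0$, then $\M_\tau\psi\in\Ham^G(S)$ and
\[
\norm{\M_\tau\psi}_G\leq e^{\kappa\tau}\norm{\psi}_G .
\]
\end{prp}

The proof starts from the variation formula for the mean curvature form of a Lagrangian. This formula is classical (compare \cite{Oh90,Sm}), and we derive it in the form we need. The evolution of Hamiltonian diffeomorphisms under this flow is also considered in \cite{HT}.

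\begin{proof}
Let $H$ be an invariant Hamiltonian whose flow $(\psi_s)_{s\in[0,1]}$ ends at $\psi$. Let $F:S\times[0,1]\times[0,\infty)\to X$ be the solution of
\[
\partial_\tau F=\vec H,\qquad F(x,s,0)=(x,\psi_s(x)),
\]
where $\vec H$ is the mean curvature vector. Thus $F(\cdot,s,\tau)$ parametrises the graph of $\M_\tau\psi_s$. We identify vectors tangent to $S$ with their images under $dF$. The operators $\dv$, $d^*$ and $\Delta$ refer to the metric induced on $S$ by $F(\cdot,s,\tau)$. Define two one-forms and a function on $S$, depending on $(s,\tau)$, by
\[
\alpha(V):=\Omega(\partial_sF,V),\qquad
\sigma(V):=\Omega(\vec H,V),\qquad
m:=\Omega(\partial_sF,\vec H).
\]
Then $F^*\Omega=ds\wedge\alpha+d\tau\wedge\sigma+m\,ds\wedge d\tau$. This form is closed, so $\alpha$ is closed on $S$ and
\begin{equation}\label{eq:closed}
\partial_\tau\alpha=\partial_s\sigma+dm .
\end{equation}

\textbf{Step 1}: $\alpha$ solves a heat equation.

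An oriented orthonormal frame $e_1,e_2$ of the Lagrangian is a unitary frame of $TX$. Hence $e_1\wedge e_2$ is a globally defined unit section of $F^*\Lambda^2_{\mathbb C}TX$. Its connection form is $i\mathcal A$, where $\mathcal A(Y)=\sum_j\langle\nabla_Ye_j,Je_j\rangle$. The curvature of $\Lambda^2_{\mathbb C}TX$ is $-i$ times the Ricci form, so
\begin{equation}\label{eq:curv}
d\mathcal A=-\kappa F^*\Omega .
\end{equation}
On a Lagrangian the tensor $\langle\mathrm{II}(\cdot,\cdot),J\cdot\rangle$ is totally symmetric. For $V$ tangent to $S$ this gives
\[
\mathcal A(V)=\langle\vec H,JV\rangle=-\sigma(V).
\]
Write $\partial_sF=\xi+T$ with $\xi$ normal and $T$ tangent. Then $J\xi$ is the tangent vector dual to $\alpha$, and $m=-\sigma(T)$. Since $\nabla_{\partial_s}e_j-\nabla_{e_j}\partial_sF$ is tangent,
\[
\mathcal A(\partial_s)=\sum_j\langle\nabla_{e_j}\xi,Je_j\rangle-\sigma(T)=-\dv\alpha+m .
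\]
Evaluating \eqref{eq:curv} on $(\partial_s,V)$ yields $\partial_s\sigma+dm=d(\dv\alpha)+\kappa\alpha$. By \eqref{eq:closed}, and because $\alpha$ is closed,
\begin{equation}\label{eq:heatform}
\partial_\tau\alpha=-(dd^*+d^*d)\alpha+\kappa\alpha .
\end{equation}

\textbf{Step 2}: the Hamiltonian of the deformed path.

At $\tau=0$ we have $\alpha=-d(H_s\circ\psi_s)$. Let $h$ be the solution of the linear problem
\[
\partial_\tau h=\Delta h+\kappa h,\qquad h(\cdot,s,0)=H_s\circ\psi_s .
\]
Then $-dh$ solves \eqref{eq:heatform} with the same initial value as $\alpha$, so $\alpha=-dh$ at all times. The maximum principle for $e^{-\kappa\tau}h$ gives
\[
\osc h(\cdot,s,\tau)\leq e^{\kappa\tau}\osc H_s .
\]

Fix $\tau$. Let $p_s:S\to S$ be the second component of $F(\cdot,s,\tau)$, which is a diffeomorphism, and let $Y_s$ be the vector field generating the path $s\mapsto\M_\tau\psi_s$. Up to a vector tangent to the graph, $\partial_sF$ equals $(0,Y_s\circ p_s)$. Hence $\alpha=p_s^*\big(\omega(Y_s,\cdot)\big)$. The path therefore is the flow of the Hamiltonian $h(\cdot,s,\tau)\circ p_s^{-1}$, and it goes from $\id$ to $\M_\tau\psi$. By uniqueness $F$ is equivariant and $h$ is invariant, so this Hamiltonian is invariant. Its norm is at most $e^{\kappa\tau}\norm{H}_{(1,\infty)}$.
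\end{proof}

\section{The smoothing estimate}\label{sec:smoothing}

This section is devoted to the following statement.

\begin{prp}\label{prp:smoothing}
Let $\varphi$ be an area-preserving diffeomorphism of $S$ and let $\varepsilon>0$. There are $r_0,C>0$ with the following property. If $\psi$ is an area-preserving diffeomorphism and $r:=d_{C^0}(\varphi,\psi)\leq r_0$, then for some $\tau\leq Cr^2$,
\[
d_{C^0}(\M_\tau\psi,\varphi)\leq Cr
\qquad\text{and}\qquad
d_{C^1}(\M_\tau\psi,\varphi)\leq\varepsilon .
\]
\end{prp}

We have no bound on the area of the graph of $\psi$, so regularity theorems of Brakke type, which assume a density bound, do not apply. We follow instead the approach of Savin \cite{Sa07,Sa17}, who proved an $\varepsilon$-regularity theorem for the minimal surface system by non-variational methods. Related parabolic results are \cite{YW}, for scalar equations, and \cite{DGS}, under a density bound. We give a complete proof of the version needed here.

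\subsection{The equation}

Choose coordinates $x$ and $y$ on the two factors of $X$. Let $g,g'$ be the matrices of the metric in these charts and $\Gamma,\Gamma'$ the Christoffel symbols. A family of graphs $y=u(x,t)$ moves by mean curvature if and only if
\begin{equation}\label{eq:system}
\partial_tu=a^{ij}\partial_{ij}u+b^k\partial_ku+f,
\qquad a=\big(A+Du^{T}B\,Du\big)^{-1},
\end{equation}
where $D$ denotes the derivative in $x$, and
\[
A=g(x),\qquad B=g'(u),\qquad b^k=-a^{ij}\Gamma^k_{ij}(x),\qquad
f^l=a^{ij}\,\Gamma'^{\,l}_{pq}(u)\,\partial_iu^p\,\partial_ju^q .
\]
Since $a\leq A^{-1}$ and $Du\,a\,Du^T\leq B^{-1}$, the terms $b$ and $f$ are bounded independently of $Du$. The matrix $a$, however, degenerates where $Du$ is large. We retain only this structure. Put $Q_\rho:=\{|x|<\rho,\ |t|<\rho^2\}\subset\R^2\times\R$.

\begin{defn}
Let $0<\delta\leq\frac12$ and $\eta>0$. A \emph{$(\delta,\eta)$-solution} is a smooth map $u:Q_1\to\R^2$ which satisfies \eqref{eq:system} for some functions $A,B,b,f$ on $Q_1$, where $A$ and $B$ are symmetric matrices and
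\[
|A-I|\leq\delta,\qquad |B-I|\leq\delta,\qquad |b|\leq\eta,\qquad |f|\leq\eta .
\]
\end{defn}

The rescaling $u\mapsto\rho^{-1}u(\rho x,\rho^2t)$ preserves the form of \eqref{eq:system} and multiplies $b$ and $f$ by $\rho$. In what follows, affine maps depend on $x$ only.

\begin{prp}\label{prp:local}
For every $\Lambda>0$ there are $\delta,C_0>0$ with the following property. Let $0<r\leq\delta$, let $u$ be a $(\delta,\delta r)$-solution, and let $\ell$ be an affine map with $|D\ell|\leq\Lambda$ and $|u-\ell|\leq r$ on $Q_1$. Then
\[
|Du(0,0)-D\ell|\leq C_0r .
\]
\end{prp}

\subsection{The linear limit}

The main step towards Proposition \ref{prp:local} is a compactness lemma.

\begin{lem}\label{lem:compact}
Let $\delta_n,r_n\to0$ be positive, and let $u_n$ be $(\delta_n,\delta_nr_n)$-solutions. Suppose that $|u_n-\ell_n|\leq r_n$ on $Q_1$, where the $\ell_n$ are affine and $D\ell_n\to P$. Then a subsequence of $w_n:=(u_n-\ell_n)/r_n$ converges locally uniformly in $Q_1$ to a smooth solution of
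\[
\partial_tw=a_\infty^{ij}\partial_{ij}w,\qquad a_\infty:=(I+P^TP)^{-1}.
\]
\end{lem}

\begin{proof}
We have $|w_n|\leq1$ and
\[
\partial_tw_n=a_n^{ij}\partial_{ij}w_n+b_n^k\partial_kw_n+e_n ,
\]
where $0<a_n\leq2I$, and where $b_n$ and $e_n:=(f_n+D\ell_n\,b_n)/r_n$ tend to zero uniformly.

\medskip
\textbf{Step 1}: the equation does not degenerate at contact points.

Fix a unit vector $\nu\in\R^2$ and $\beta>0$, and put
\begin{equation}\label{eq:v}
v_n:=\nu\cdot w_n+\beta|w_n|^2 .
\end{equation}
We claim that, for each fixed $N>0$, the following holds uniformly in $z\in Q_1$ as $n\to\infty$:
\begin{equation}\label{eq:contact}
\begin{gathered}
\text{if}\quad D^2v_n(z)\leq NI,\quad \partial_tv_n(z)\geq-N\quad\text{and}\quad|Dv_n(z)|\leq N,\\
\text{then}\quad \partial_tv_n(z)-a_\infty^{ij}\partial_{ij}v_n(z)\leq o(1).
\end{gathered}
\end{equation}
It suffices to check this along an arbitrary subsequence, at points $z_n$ satisfying the hypotheses. Set $E_n:=\tr(Dw_n\,a_n\,Dw_n^T)\geq0$. Then
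\begin{equation}\label{eq:vid}
\partial_tv_n-a_n^{ij}\partial_{ij}v_n=b_n\cdot Dv_n+(\nu+2\beta w_n)\cdot e_n-2\beta E_n .
\end{equation}
At $z_n$ this gives
\begin{equation}\label{eq:twoterms}
2\beta E_n+\tr\big(a_n(NI-D^2v_n)\big)\leq5N+o(1).
\end{equation}
Both terms on the left are non-negative, so $E_n(z_n)$ is bounded. Let $R_n:=r_nDw_n(z_n)=Du_n(z_n)-D\ell_n$. By the formula for $a_n$, there is $c>0$ independent of $n$ such that $a_n(z_n)\geq c(1+|R_n|^2)^{-1}I$. Hence
\[
\frac{c\,|R_n|^2}{1+|R_n|^2}\leq r_n^2E_n(z_n)\longrightarrow0 .
\]
Thus $R_n\to0$ and $a_n(z_n)\to a_\infty$. As $a_\infty$ is positive definite, \eqref{eq:twoterms} now shows that $D^2v_n(z_n)$ is bounded. We may therefore replace $a_n$ by $a_\infty$ on the left of \eqref{eq:vid} with an error $o(1)$, and \eqref{eq:contact} follows.

From now on we only use \eqref{eq:contact} and the bound $|w_n|\leq1$. After a linear change of the variable $x$ we may assume that $a_\infty=I$. The domain becomes a bounded open cylinder, which we call $Q$. Pass to a subsequence along which the closures of the graphs of the $w_n$ converge, in the Hausdorff distance, to a compact set $\K\subset\overline Q\times\R^2$. For $z\in Q$ let $\K(z)\subset\R^2$ be its fibre. It is non-empty, and each of its elements is a limit of $w_n(z_n)$, along the whole subsequence, for some $z_n\to z$.

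\medskip
\textbf{Step 2}: $\K(z)$ is a single point for almost every $z$.

We use the parabolic Alexandrov--Bakelman--Pucci argument of Krylov and Tso \cite{Ts}, keeping track of the sharp constant. Fix $\mu>0$ and a compact set $Z\subset Q$ whose complement has Lebesgue measure $|Q\setminus Z|\leq\mu$. Fix $\varepsilon>0$ so small that, for all $(y,s)\in Z$,
\[
U(y,s):=\{|x-y|\leq3\sqrt\varepsilon,\ |t-s|\leq2\varepsilon\}\subset Q .
\]
Take $v=v_n$ as in \eqref{eq:v} with $\beta=\frac1{10}$, so that $|v|<2$, and put
\[
\Phi_y(x,t):=\varepsilon v(x,t)+t-\tfrac12|x-y|^2 .
\]
Call $z=(x,t)\in Q$ a \emph{contact point} for $(y,s)\in Z$ if $\Phi_y(z)=s$ and $\Phi_y\leq s$ at all points of $Q$ of time at most $t$.

The set $\{\Phi_y\geq s,\ t\leq s+2\varepsilon\}$ contains $(y,s+2\varepsilon)$ and is contained in $U(y,s)$. It therefore has a point of least time, and this is a contact point. Conversely, a contact point satisfies $\Phi_y(y,t)\leq s$, so $t\leq s+2\varepsilon$ and the point lies in $U(y,s)$. It follows that the set $\mathcal C$ of all contact points, for all $(y,s)\in Z$, is compact.

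At a contact point for $(y,s)$ we have
\begin{equation}\label{eq:atcontact}
\varepsilon Dv=x-y,\qquad I-\varepsilon D^2v\geq0,\qquad 1+\varepsilon\partial_tv\geq0 .
\end{equation}
So $Z$ is contained in the image of $\mathcal C$ under the smooth map
\[
(x,t)\longmapsto(y,s)=\Big(x-\varepsilon Dv,\ t+\varepsilon v-\tfrac{\varepsilon^2}2|Dv|^2\Big).
\]
For this map $ds=(1+\varepsilon\partial_tv)\,dt+\varepsilon Dv\cdot dy$, so its Jacobian is $(1+\varepsilon\partial_tv)\det(I-\varepsilon D^2v)$. By \eqref{eq:atcontact}, the hypotheses of \eqref{eq:contact} hold on $\mathcal C$ with $N$ depending only on $\varepsilon$. The inequality between the arithmetic and geometric means then gives, on $\mathcal C$,
\[
0\leq(1+\varepsilon\partial_tv)\det(I-\varepsilon D^2v)
\leq\Big(1+\frac\varepsilon3(\partial_tv-\Delta v)\Big)^3\leq1+o(1).
\]
By the area formula $|Z|\leq(1+o(1))|\mathcal C|$. Hence $|Q\setminus\mathcal C|\leq2\mu$ for large $n$.

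Let $\mathcal C_n$ be the intersection of the four contact sets obtained for $\nu=(\pm1,0)$ and $\nu=(0,\pm1)$. Then $|Q\setminus\mathcal C_n|\leq8\mu$ for large $n$. Let $z\in\mathcal C_n$, and let $z'\in Q$ be a point which is not later than $z$. The definition of contact points gives $v_n(z')-v_n(z)\leq L|z'-z|$ for each of the four vectors $\nu$, with $L$ depending only on $\varepsilon$ and $Q$. Therefore
\[
\nu\cdot\big(w_n(z')-w_n(z)\big)\leq L|z'-z|+\tfrac15|w_n(z')-w_n(z)| .
\]
For one of the four vectors, the left side is at least $|w_n(z')-w_n(z)|/\sqrt2$. Since $\frac1{\sqrt2}-\frac15>\frac12$, we obtain
\begin{equation}\label{eq:lip}
|w_n(z')-w_n(z)|\leq2L|z'-z| .
\end{equation}

Let $\mathcal C_\infty$ be the set of points which belong to infinitely many $\mathcal C_n$. By Fatou's lemma $|Q\setminus\mathcal C_\infty|\leq8\mu$. If $z\in\mathcal C_\infty$ and $z'\in Q$ is strictly earlier than $z$, then \eqref{eq:lip}, applied at points converging to $z'$, gives
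\[
\operatorname{diam}\K(z')\leq4L|z'-z| .
\]
A Lebesgue density point $z'$ of $\mathcal C_\infty$ is a limit of strictly later points of $\mathcal C_\infty$, so $\K(z')$ is a single point. As $\mu$ is arbitrary, Step 2 is proved.

\medskip
\textbf{Step 3}: a comparison principle.

For a unit vector $\nu$ let $h_\nu(z):=\max\{\nu\cdot k : k\in\K(z)\}$. This function is bounded and upper semicontinuous on $Q$. Let $V=\mathbb D\times(t_0,t_1)$, where $\mathbb D$ is an open round disc and $\overline V\subset Q$. Let $\zeta$ be continuous on $\overline V$ and solve the heat equation in $V$. We claim that if $h_\nu\leq\zeta$ on the parabolic boundary of $V$, then $h_\nu\leq\zeta$ in $V$.

Suppose instead that $h_\nu-\zeta=4c>0$ at some $(x_*,t_*)\in V$. Choose $0<\beta\leq c$ with $\beta/(t_1-t_*)\leq c$, and take $v_n$ as in \eqref{eq:v}. The function
\[
v_n-\zeta-\frac{\beta}{t_1-t}
\]
attains its maximum over $\overline{\mathbb D}\times[t_0,t_1)$ at some point $z_n$, and this maximum is at least $2c$ for large $n$. The points $z_n$ stay away from $t=t_1$. They cannot accumulate at a point $z$ of the parabolic boundary, because that would give $2c\leq h_\nu(z)+\beta-\zeta(z)\leq c$. So for large $n$ they lie in a fixed compact subset of $V$. At $z_n$ we then have
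\[
Dv_n=D\zeta,\qquad D^2v_n\leq D^2\zeta,\qquad
\partial_tv_n=\partial_t\zeta+\frac{\beta}{(t_1-t)^2}.
\]
The hypotheses of \eqref{eq:contact} hold with a fixed $N$, while $\partial_tv_n-\Delta v_n\geq\beta/(t_1-t_0)^2$. This contradiction proves the claim.

\medskip
\textbf{Step 4}: conclusion.

For $z\in V$ let $m_z$ be the caloric measure on the parabolic boundary of $V$, that is, the probability measure which represents the value at $z$ of the solution of the Dirichlet problem for the heat equation. It is absolutely continuous with respect to area, its density being given by the Dirichlet heat kernel of the disc and its normal derivative. Approximating $h_\nu$ from above by continuous functions, we deduce from Step 3 that $h_\nu(z)\leq\int h_\nu\,dm_z$.

By Step 2 and Fubini's theorem, every point of $Q$ lies in a cylinder $V$ such that $\K$ is single-valued almost everywhere on the parabolic boundary of $V$. For $z$ in such a cylinder,
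\[
\int h_\nu\,dm_z\ \geq\ h_\nu(z)\ \geq\ -h_{-\nu}(z)\ \geq\ -\int h_{-\nu}\,dm_z\ =\ \int h_\nu\,dm_z .
\]
So $h_\nu=-h_{-\nu}$ everywhere in $Q$, and this function solves the heat equation. In other words, over $Q$ the set $\K$ is the graph of a smooth solution $w$. Hausdorff convergence of the graphs now implies that $w_n\to w$ locally uniformly.
\end{proof}

\subsection{Proof of the estimates}

\begin{proof}[Proof of Proposition \ref{prp:local}]
Consider the solutions of $\partial_tw=a^{ij}\partial_{ij}w$ on $Q_1$ with $|w|\leq1$, where $a=(I+P^TP)^{-1}$ is constant and $|P|\leq\Lambda+1$. By the interior estimates for the heat equation, there is $C_1=C_1(\Lambda)\geq1$ such that all of them satisfy
\[
|Dw(0,0)|\leq C_1,\qquad
|w-w(0,0)-Dw(0,0)x|\leq C_1\rho^2\ \text{ on }Q_\rho,\quad\rho\leq\tfrac12 .
\]
Fix $\rho:=1/(4C_1)$. We claim that the following holds for all small enough $\delta$.
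\begin{quote}
If $0<r\leq\delta$, if $u$ is a $(\delta,\delta r)$-solution, and if $|u-\ell|\leq r$ on $Q_1$ with $|D\ell|\leq\Lambda+1$, then there is an affine map $\ell'$ with $|D\ell'-D\ell|\leq C_1r$ and $|u-\ell'|\leq\rho r/2$ on $Q_\rho$.
\end{quote}
Otherwise there are counterexamples $u_n,\ell_n,r_n$ with $\delta_n\to0$. After passing to a subsequence, Lemma \ref{lem:compact} provides a limit $w$. The maps $\ell_n':=\ell_n+r_n\big(w(0,0)+Dw(0,0)x\big)$ satisfy $|u_n-\ell_n'|\leq r_n(\rho/4+o(1))$ on $Q_\rho$, which is a contradiction.

Fix such a $\delta$ with $2C_1\delta\leq1$, and let $u,\ell,r$ be as in the proposition. The map $\rho^{-1}u(\rho x,\rho^2t)$ is a $(\delta,\delta r/2)$-solution. By the claim it lies within $r/2$ of an affine map with linear part $D\ell'$. Iterating, we find matrices $P_k$ with $P_0=D\ell$ and $|P_{k+1}-P_k|\leq2^{-k}C_1r$, such that on $Q_1$ the map $\rho^{-k}u(\rho^kx,\rho^{2k}t)$ lies within $2^{-k}r$ of an affine map with linear part $P_k$. The iteration never stops, because $|P_k|\leq\Lambda+2C_1r\leq\Lambda+1$. Since $u(\cdot,0)$ is differentiable at the origin, $P_k\to Du(0,0)$. This proves the proposition with $C_0=2C_1$.
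\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:smoothing}]
We may assume that $r>0$. The constants $C_2,C_3,C_4$ below depend only on $S$ and $\varphi$.

Let $\mathcal D:X\to\R$ be the squared distance to the graph of $\varphi$. It is smooth on a closed tubular neighbourhood of this graph, and its Hessian is non-negative at the points of the graph. Hence $\Hess\mathcal D\geq-C_2\sqrt{\mathcal D}$ on the neighbourhood, for some $C_2>0$. Let $F$ be the mean curvature flow of the graph of $\psi$, parametrised so that $\partial_\tau F=\vec H$. As long as it stays in the neighbourhood, at a spatial maximum of $\mathcal D\circ F$ we have
\[
\partial_\tau(\mathcal D\circ F)=\Delta(\mathcal D\circ F)-\sum_{j=1}^2\Hess\mathcal D(e_j,e_j)\leq2C_2\sqrt{\mathcal D\circ F}.
\]
Initially $\mathcal D\circ F\leq r^2$. By the last inequality there is no first time at which $\max\mathcal D\circ F$ reaches $(2r+2C_2\tau)^2$, provided that $2r+2C_2\tau$ is less than the radius of the neighbourhood. Since $\varphi$ is Lipschitz, we obtain
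\begin{equation}\label{eq:barrier}
d_{C^0}(\M_\tau\psi,\varphi)\leq C_3(r+\tau)
\end{equation}
whenever $r+\tau$ is small enough, depending only on $\varphi$.

Let $\Lambda:=\max|d\varphi|$, and let $\delta,C_0$ be given by Proposition \ref{prp:local}. Fix $x_0\in S$ and use normal coordinates centred at $x_0$ and at $\varphi(x_0)$. In these coordinates $\varphi(x)=Px+O(|x|^2)$ with $|P|\leq\Lambda$. By \eqref{eq:barrier}, for small $r$ and $\varrho$,
\[
|\M_\tau\psi(x)-Px|\leq C_4(r+\varrho^2)\qquad\text{if }|x|<\varrho,\quad 0<\tau<2\varrho^2 .
\]
Given $\lambda\in(0,\delta]$, take $\varrho:=2C_4r/\lambda$ and define on $Q_1$
\[
u(x,t):=\varrho^{-1}\big(\M_{\varrho^2(1+t)}\psi\big)(\varrho x).
\]
Then $|u-Px|\leq\lambda/2+C_4\varrho$. Moreover $u$ solves \eqref{eq:system}, with $A-I$, $B-I$, $b$ and $f$ all of size $O(\varrho)$, uniformly in $x_0$ and $\psi$. So if $r$ is small enough in terms of $\lambda$ and $\varphi$, then $u$ is a $(\delta,\delta\lambda)$-solution with $|u-Px|\leq\lambda$. Proposition \ref{prp:local} gives
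\[
|D(\M_{\varrho^2}\psi)(0)-P|\leq C_0\lambda .
\]
This holds for every $x_0$. Together with \eqref{eq:barrier} it proves the proposition for $\tau=\varrho^2$, once we choose first $\lambda$ and then $r_0$ small enough.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Closed surfaces}

By uniformisation and Moser's theorem, every area form on a closed connected surface is the area form of a metric of constant curvature. For closed surfaces, Theorem \ref{thm:main} is thus the case $G=\{1\}$ of the following statement, in which $S$ and $G$ are as in Section \ref{sec:flow}.

\begin{thm}\label{thm:closed}
For every $\varphi\in\Ham^G(S)$ there is a constant $C_\varphi$ such that
\[
\norm{\varphi}_G\leq\norm{\psi}_G+C_\varphi\,d_{C^0}(\varphi,\psi)\qquad\text{for all }\psi\in\Ham^G(S).
\]
\end{thm}

We need a standard fact about $C^1$-small maps.

\begin{lem}\label{lem:C1}
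There is a constant $C$ such that every $\chi\in\Ham^G(S)$ which is sufficiently $C^1$-close to the identity satisfies $\norm{\chi}_G\leq C\,d_{C^0}(\chi,\id)$.
\end{lem}
\begin{proof}
Choose a $G$-equivariant Weinstein chart around the diagonal of $X$. In this chart the graph of $\chi$ is the graph of an invariant closed one-form $\theta$, which is $C^1$-small and satisfies $\max|\theta|\leq C'd_{C^0}(\chi,\id)$. The forms $s\theta$, $s\in[0,1]$, correspond to an equivariant symplectic isotopy from $\id$ to $\chi$, of flux $\pm[\theta]$. Since $\chi$ is Hamiltonian, $[\theta]$ lies in the flux group of $S$; see \cite[Section 10.2]{MS}. This group is a lattice for the torus and is zero otherwise, so $[\theta]=0$.

Write $\theta=dW$ with $W$ invariant. At each time, the Hamiltonian of the isotopy is $\pm W$ composed with an equivariant diffeomorphism. Hence $\norm{\chi}_G\leq\osc W\leq\operatorname{diam}(S)\max|\theta|$.
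\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Choose $\varepsilon>0$ so small that Lemma \ref{lem:C1} applies to $\varphi^{-1}\chi$ whenever $\chi\in\Ham^G(S)$ and $d_{C^1}(\chi,\varphi)\leq\varepsilon$. Let $r_0,C$ be given by Proposition \ref{prp:smoothing}, and put $r:=d_{C^0}(\varphi,\psi)$. If $r>r_0$, the inequality holds as soon as $C_\varphi\geq\norm{\varphi}_G/r_0$. It is also trivial if $\norm{\psi}_G\geq\norm{\varphi}_G$.

In the remaining case, take the time $\tau\leq Cr^2$ provided by Proposition \ref{prp:smoothing}. By Proposition \ref{prp:length} and Lemma \ref{lem:C1},
\begin{align*}
\norm{\varphi}_G&\leq\norm{\M_\tau\psi}_G+\norm{\varphi^{-1}\M_\tau\psi}_G
\leq e^{\kappa\tau}\norm{\psi}_G+C'r\\
&\leq\norm{\psi}_G+\big(e^{|\kappa|Cr^2}-1\big)\norm{\varphi}_G+C'r ,
\end{align*}
where $C'$ does not depend on $\psi$. The last two terms are $O(r)$.
\end{proof}

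\subsection{Surfaces with boundary}

Assume now that $\Sigma$ has $p\geq1$ boundary components, and let $\varphi_n\to\varphi$ be as in Theorem \ref{thm:main}. Capping off the boundary is not enough, since the energy may drop in the closed surface. We pass to a branched cover instead, where the symmetry forces the isotopies to fix a point in each cap.

Choose a primitive $\lambda$ of $\omega$ which is positive on the oriented boundary, so that its Liouville vector field points outwards. For $\delta>0$ let $\Sigma_\delta$ be the open surface obtained by attaching to $\Sigma$ the collars $\big([0,\delta)_t\times\partial\Sigma,\ d(e^t\lambda)\big)$. We extend $\varphi$ by the identity, and write $\norm{\varphi}_{\Sigma_\delta}$ for its Hofer norm computed with compactly supported Hamiltonians on $\Sigma_\delta$.

\begin{lem}\label{lem:collar}
$\norm{\varphi}\leq\liminf_{\delta\to0}\norm{\varphi}_{\Sigma_\delta}$.
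\end{lem}
\begin{proof}
The Liouville flow at time $-\delta$ is a diffeomorphism $f_\delta$ from $\Sigma_\delta$ onto the interior of $\Sigma$, with $f_\delta^*\omega=e^{-\delta}\omega$. If $K$ generates $\varphi$ on $\Sigma_\delta$, then $e^{-\delta}K\circ f_\delta^{-1}$ generates $f_\delta\varphi f_\delta^{-1}$ on $\Sigma$. So $\norm{f_\delta\varphi f_\delta^{-1}}\leq\norm{\varphi}_{\Sigma_\delta}$. If $H$ is a fixed Hamiltonian generating $\varphi$ on $\Sigma$, then $e^{-\delta}H\circ f_\delta^{-1}\to H$ uniformly as $\delta\to0$. Hence $d_H(f_\delta\varphi f_\delta^{-1},\varphi)\to0$.
\end{proof}

Fix $\delta$. In action-angle coordinates each collar is a punctured round disc. Filling in the punctures $q_1,\dots,q_p$, we obtain a closed symplectic surface
\[
\widehat\Sigma=\Sigma\cup D_1\cup\dots\cup D_p,\qquad
\Sigma_\delta=\widehat\Sigma\setminus\{q_1,\dots,q_p\}.
\]
In the interior of each disc $D_j$ choose three disjoint arcs, one of which ends at $q_j$. Let $\pi:S\to\widehat\Sigma$ be the double cover obtained by cutting two copies of $\widehat\Sigma$ along these arcs and gluing them crosswise. It is branched over the set $\mathcal P$ of the $6p$ endpoints, which we also regard as a subset of $S$. The surface $S$ is connected, it has genus at least two by the Riemann--Hurwitz formula, and $\pi^{-1}(\Sigma)$ consists of two copies of $\Sigma$.

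Around each point of $\mathcal P$ choose a Darboux chart of $\widehat\Sigma$, and give $S$ the chart in which $\pi$ reads $(r,\vartheta)\mapsto(r/\sqrt2,2\vartheta)$ in polar coordinates. Then $\pi^*\omega$ extends to a smooth area form on $S$. The new charts are Darboux charts, and in them the deck involution is $x\mapsto-x$. Let $G$ be the group generated by this involution.

The hyperbolic metric in a $G$-invariant conformal class is invariant. After scaling it and applying Moser's argument with an invariant primitive, we obtain an invariant metric of constant curvature with area form $\pi^*\omega$. We are thus in the setting of Theorem \ref{thm:closed}.

For $\psi\in\Ham_c(\Sigma)$ let $\tilde\psi$ act as $\psi$ on both copies of $\Sigma$, and as the identity elsewhere. Pulling back Hamiltonians shows that $\tilde\psi\in\Ham^G(S)$ and $\norm{\tilde\psi}_G\leq\norm{\psi}$. Since $\tilde\varphi_n\to\tilde\varphi$ uniformly, Theorem \ref{thm:closed} gives
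\begin{equation}\label{eq:upstairs}
\norm{\tilde\varphi}_G\leq\liminf_n\norm{\varphi_n}.
\end{equation}

\begin{lem}\label{lem:descent}
$\norm{\varphi}_{\Sigma_\delta}\leq\norm{\tilde\varphi}_G$.
\end{lem}
\begin{proof}
Let $K$ be an invariant Hamiltonian on $S$ whose flow $k_t$ ends at $\tilde\varphi$. The flow commutes with the involution, so it fixes every point of $\mathcal P$. Let $H$ be a Hamiltonian generating $\varphi$ on $\Sigma$, and let $\tilde H$ be its pullback, which vanishes near $\mathcal P$. Then $l_t:=(\phi^t_{\tilde H})^{-1}k_t$ is a loop based at the identity, and it agrees with $k_t$ near $\mathcal P$.

\medskip
\textbf{Step 1}: at an arbitrarily small cost, $k_t$ may be taken to be the identity near $\mathcal P$.

Fix $q\in\mathcal P$. We first check that the loop $dk_t(q)$ in $SL_2(\R)$ is contractible. Lift $l_t$ to the universal cover of $S$, starting at the identity. The lifted isotopy fixes a lift $\hat q$ of $q$, so it is again a loop, and it moves all points by a bounded distance. The winding number around $\hat q$ of the trajectory of a point $x\neq\hat q$ does not depend on $x$. It is zero when $x$ is far from $\hat q$, and when $x$ is close to $\hat q$ it is the class of $dk_t(q)$ in $\pi_1(SL_2(\R))\cong\mathbb Z$.

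Now work in the Darboux chart at $q$. Concatenate a contraction of the linear loop with the family $x\mapsto k_t(sx)/s$. After reparametrisation, this gives a smooth family $k_{t,s}$, $(t,s)\in[0,1]^2$, of odd area-preserving maps defined near the origin, such that
\[
k_{t,1}=k_t,\qquad k_{t,0}=k_{0,s}=k_{1,s}=\id .
\]
Near the origin, the path $s\mapsto k_{t,s}$ is generated by a Hamiltonian $Y_{t,s}$ with $Y_{t,s}(0)=0$. This function is even, hence $O(|x|^2)$, and it vanishes for $t=0,1$. Let $\chi$ be a radial cut-off function, supported in the unit disc and equal to $1$ near the origin. For small $\varrho>0$, let $c_t$ be the time-one map, in the variable $s$, of $\chi(x/\varrho)Y_{t,s}(x)$. Then $c_t$ is a loop of odd area-preserving maps, based at the identity and supported in the disc of radius $\varrho$, and $c_t=k_t$ near the origin.

The rescaled map $x\mapsto c_t(\varrho x)/\varrho$ is the time-one map of $\chi(x)\varrho^{-2}Y_{t,s}(\varrho x)$. These functions remain bounded in $C^\infty$, in all the variables $(t,s,x)$, as $\varrho\to0$. So the compactly supported Hamiltonian generating the rescaled loop is bounded, and the one generating $t\mapsto c_t$ is $O(\varrho^2)$. It is also even.

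We do this at every point of $\mathcal P$ and replace $k_t$ by $c_t^{-1}k_t$. The endpoint is unchanged, the Hamiltonian is still invariant, and its norm grows by at most $O(\varrho^2)$.

\medskip
\textbf{Step 2}: the Hamiltonian may be made to vanish near the points $q_j$.

After Step 1, $K_t$ is locally constant on a fixed neighbourhood of $\mathcal P$. It therefore descends to a smooth Hamiltonian $\widehat K$ on $\widehat\Sigma$, which generates $\varphi$. Subtracting a function of time from $K$, we arrange that $\widehat K_t(q_1)=0$. Put $m_j(t):=\widehat K_t(q_j)$.

Let $\gamma$ be an arc in $S$ from $q_1$ to $q_j$. The loop $l_t$ fixes its endpoints, so the arcs $l_t(\gamma)$ sweep out a sphere. The loop is generated by $(K_t-\tilde H_t)\circ\phi^t_{\tilde H}$, so this sphere has area $\pm\int_0^1m_j(t)\,dt$. Since $\pi_2(S)=0$, we get
\begin{equation}\label{eq:meanzero}
\int_0^1m_j(t)\,dt=0 .
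\end{equation}

Choose disjoint neighbourhoods $U_j$ of the points $q_j$ on which $\widehat K_t\equiv m_j(t)$. Choose functions $\chi_j:\widehat\Sigma\to[0,1]$, supported in $U_j$ and equal to $1$ near $q_j$, and set
\[
K'_t:=\widehat K_t-\sum_{j=1}^pm_j(t)\chi_j .
\]
This Hamiltonian has compact support in $\Sigma_\delta$. On $U_j$ its values lie between $0=\widehat K_t(q_1)$ and $m_j(t)=\widehat K_t(q_j)$, so $\osc K'_t\leq\osc K_t$. Its flow on $U_j$ is a reparametrisation of the flow of $\chi_j$, and by \eqref{eq:meanzero} it returns to the identity at time one. Outside the sets $U_j$ the flow is unchanged. Hence $K'$ generates $\varphi$.
\end{proof}

By \eqref{eq:upstairs} and Lemma \ref{lem:descent}, we have $\norm{\varphi}_{\Sigma_\delta}\leq\liminf_n\norm{\varphi_n}$ for every $\delta>0$. Lemma \ref{lem:collar} now gives \eqref{eq:lsc}, and the proof of Theorem \ref{thm:main} is complete.

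\section{Hofer norms for groups of homeomorphisms}\label{sec:homeo}

\begin{proof}[Proof of Theorem \ref{thm:homeo}]
By the definitions, $\norm{h}_0\leq\norm{h}_{OM}$ for every hameomorphism $h$, and $\norm{\varphi}_{OM}\leq\norm{\varphi}$ for every $\varphi\in\Ham_c(\Sigma)$. Theorem \ref{thm:main} says that $\norm{\varphi}\leq\norm{\varphi}_0$. This proves \textit{i)}.

For \textit{ii)}, let $H_n$ be a sequence as in the definition of the hameomorphism $h$. Put $\varphi_n:=\phi^1_{H_n}$ and $\varepsilon_n:=\lim_m\norm{H_m-H_n}_{(1,\infty)}$, so that $\varepsilon_n\to0$. Fix $n$, and let $K$ be any Hamiltonian generating $\varphi_n$. The isotopies $\phi^t_K(\phi^t_{H_n})^{-1}\phi^t_{H_m}$ are generated by
\[
K+(H_m-H_n)\circ\phi^t_{H_n}\circ(\phi^t_K)^{-1}.
\]
As $m\to\infty$ these Hamiltonians form a Cauchy sequence, and the isotopies converge uniformly to one ending at $h$. Hence $\norm{h}_{OM}\leq\norm{\varphi_n}+\varepsilon_n$.

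On the other hand, $\norm{\cdot}_0$ satisfies the triangle inequality, and $\varphi_m^{-1}\varphi_n\to h^{-1}\varphi_n$ uniformly. By \textit{i)},
\[
\norm{\varphi_n}=\norm{\varphi_n}_0\leq\norm{h}_0+\norm{h^{-1}\varphi_n}_0\leq\norm{h}_0+\varepsilon_n .
\]
Letting $n\to\infty$ gives $\norm{h}_{OM}\leq\norm{h}_0$.

For \textit{iii)}, let $(\varphi_n)$ be the sequence in question. Theorem \ref{thm:main} gives $d_H(\varphi,\varphi_n)\leq\liminf_md_H(\varphi_m,\varphi_n)$, and the right side tends to zero as $n\to\infty$.
\end{proof}

\section{A proof of non-simplicity using semicontinuity}\label{sec:simple}

The following theorem answered a question of Fathi \cite{Fa}. It is due to Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS1}, as is the normal subgroup used below; only the proof that this subgroup is proper is new. A link between M\"uller's question and non-simplicity was already pointed out in \cite{Ka}.

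\begin{thm}[\cite{CHS1}]
The group of area-preserving homeomorphisms of the disc which are the identity near the boundary is not simple.
\end{thm}
\begin{proof}
Let $\Sigma$ be a disc of area one. The elements $h$ of the group with $\norm{h}_0<\infty$ form a non-trivial subgroup. It is normal, by the approximation theorem used in Corollary \ref{cor:conj}. We have to find an element outside it.

Let $D$ be a closed disc in the interior of $\Sigma$, and let $\mathcal G$ be the closure of $\Ham_c(D)$ in the homeomorphism group of $\Sigma$. The space $\mathcal G$ is completely metrisable, and the sets $\mathcal G_m:=\{h\in\mathcal G:\norm{h}_0\leq m\}$ are closed in it. Suppose that some $\mathcal G_m$ has non-empty interior. Then there are $\varphi\in\Ham_c(D)$ and a small disc $D'\subset D$ such that $\varphi\chi\in\mathcal G_m$ for all $\chi\in\Ham_c(D')$. Let $\Cal(\phi_H^1)=\int_0^1\int_\Sigma H_t\,\omega\,dt$ be the Calabi homomorphism. By Theorem \ref{thm:main},
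\[
m\geq\norm{\varphi\chi}_0=\norm{\varphi\chi}\geq|\Cal(\varphi)+\Cal(\chi)| .
\]
This is impossible, because $\Cal$ is unbounded on $\Ham_c(D')$. By Baire's theorem, a generic element of $\mathcal G$ has infinite energy.
\end{proof}

\end{document}
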